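# Minimax change-point detection via convex duality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve Pollak's (1985) problem of minimizing the largest conditional expected delay in detecting a change of distribution, subject to a lower bound on the mean time to false alarm. The solution holds for every pair of distinct equivalent distributions and every false-alarm level. Convex duality produces a least favorable sequence of weights on the change point, and with it necessary and sufficient conditions for optimality. For a continuous likelihood ratio the minimax rule is unique: it stops when a weighted Shiryaev–Roberts statistic reaches a deterministic boundary. We obtain the corresponding solution for Brownian motion. In that model, neither Pollak's randomized rule nor a Shiryaev–Roberts rule with a head start is minimax at any level.

## 1. Introduction

Suppose that independent observations $X_1,X_2,\dots$ have law $F$ up to an unknown time $\nu$, and law $G$ afterwards. One wants to stop soon after $\nu$ and seldom before it. When $\nu$ has a geometric prior distribution, the answer has been known since Shiryaev [18]: stop when the posterior probability of a change is large enough. Flattening the prior leads to the *Shiryaev–Roberts rule*

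$$
S_n=(1+S_{n-1})\Lambda_n,\qquad T=\inf\{n\ge1:S_n\ge A\},
\tag{1.1}
$$

where $\Lambda_n=(dG/dF)(X_n)$ and $S_0=0$.

Without a prior there are two classical minimax formulations. Lorden [7] takes the worst case over both the change point and the observations preceding it. His problem was solved by Moustakides [9]. Pollak [12] averages over the preceding observations and takes the worst case over the change point alone. He proposed to run (1.1) with $S_0$ drawn from the quasi-stationary distribution, and proved that this *SRP rule* is within $o(1)$ of optimal as false alarms become rare.

Exact optimality has proved elusive. Yakir [21] claimed it for the SRP rule, but Mei [8] found a gap in the argument. Moustakides, Polunchenko and Tartakovsky [10] gave numerical evidence in favor of a deterministic head start $S_0=r$, the *SR-$r$ rule*. Polunchenko and Tartakovsky [15] then found an exponential model and a range of levels in which SR-$r$ is minimax and SRP is not. To our knowledge the general problem has remained open, even for a shift in a Gaussian mean and for Brownian motion; see [19].

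We approach it with the idea that Rudloff and Karatzas [17] used for composite hypotheses. Randomized decisions form a weak-\* compact convex set, and infinitely many linear constraints on them are dualized by an unnormalized measure. Attainment in the dual problem then makes a 0–1 structure *necessary* for optimality, as well as sufficient. We write Pollak's criterion as one linear constraint for each change point. The constraint qualification of [17] fails in this setting, and we replace it with an a priori bound on the multipliers.

Section 2 formulates the problem and Section 3 introduces its dual. The main theorem is proved in Section 4. Section 5 treats the Gaussian and Brownian models, and Section 6 compares the results with earlier work.

## 2. Detection of a change point

Let $F\ne G$ be mutually absolutely continuous probability measures. Under $P$, the observations are independent with law $F$. Under $P_\nu$, $\nu=0,1,\dots$, they are independent, the first $\nu$ with law $F$ and the rest with law $G$. Write $\mathcal F_n=\sigma(X_1,\dots,X_n)$ and $L_n=\Lambda_1\cdots\Lambda_n$, with $L_0=1$.

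A *rule* is a stopping time $T\ge1$, which may use independent randomization. Its worst conditional delay is

$$
\mathcal J(T)=\sup_{\nu:\,P(T>\nu)>0}E_\nu[T-\nu\mid T>\nu].
$$

Given $\gamma>1$, Pollak's problem is to

$$
\text{minimize }\mathcal J(T)\quad\text{subject to}\quad E[T]\ge\gamma .
\tag{2.1}
$$

A solution will be called *minimax*.

We identify a rule with its survival probabilities $\varphi_n=P(T>n\mid\mathcal F_n)$. These range over all adapted sequences with $1=\varphi_0\ge\varphi_1\ge\dots\ge0$. Indeed, any such sequence is realized by $T=\inf\{n:\varphi_n\le U\}$, with $U$ independent and uniform on $(0,1)$. The quantities

$$
p_\nu:=P(T>\nu)=E[\varphi_\nu],\qquad
D_\nu:=E_\nu[(T-\nu)^+]=\sum_{n\ge\nu}E[\varphi_nL_n/L_\nu]
$$

are linear in $\varphi$. Thus the rules with $\mathcal J(T)\le J$ form the convex set

$$
\Phi_J=\{\varphi:D_\nu\le Jp_\nu\text{ for all }\nu\ge0\}.
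$$

Our primal problem is

$$
\Gamma(J)=\sup_{\varphi\in\Phi_J}\sum_{n\ge0}p_n=\sup_{\mathcal J(T)\le J}E[T].
\tag{2.2}
$$

We shall see that (2.1) and (2.2) have the same solutions when $\gamma=\Gamma(J)$.

## 3. Duality

Fix $J>1$. To a sequence $\lambda=(\lambda_\nu)_{\nu\ge0}$ of non-negative weights, associate the statistic

$$
R_n=\sum_{\nu=0}^n\lambda_\nu\frac{L_n}{L_\nu},
\qquad\text{that is,}\qquad
R_0=\lambda_0,\quad R_n=\Lambda_nR_{n-1}+\lambda_n .
\tag{3.1}
$$

To *truncate* a rule at $N$ is to set $\varphi_n=0$ for $n>N$. This operation preserves $\Phi_J$. Let $D_\nu^N\le D_\nu$ be the value of $D_\nu$ after truncation. The Lagrangian with horizon $N$ is

$$
\mathcal L_N(\varphi,\lambda)
=\sum_{n\le N}p_n+\sum_{\nu\le N}\lambda_\nu(Jp_\nu-D_\nu^N)
=\sum_{n\le N}E[\varphi_n(1+J\lambda_n-R_n)].
\tag{3.2}
$$

By backward induction, its maximum over all rules is $C_0^N(\lambda_0)$, where $C^N_{N+1}=0$ and

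$$
C_n^N(x)=1+J\lambda_n-x+E\big[C_{n+1}^N(x\Lambda_1+\lambda_{n+1})^+\big],\qquad x\ge0 .
\tag{3.3}
$$

As $N\to\infty$, these functions increase to convex functions $C_n$ with values in $(-\infty,\infty]$, which satisfy the same recursion. The dual problem is

$$
\inf_{\lambda\ge0}\mathcal D(\lambda),\qquad \mathcal D(\lambda):=C_0(\lambda_0).
\tag{3.4}
$$

Being a supremum of affine functions of $\lambda$, the function $\mathcal D$ is convex.

The map $x\mapsto C_n(x)+x$ is non-increasing and at least $1+J\lambda_n$. Hence $C_n$ is positive to the left, and negative to the right, of

$$
b_n:=\sup\{x:C_n(x)>0\}\ \ge\ 1+J\lambda_n .
\tag{3.5}
$$

Suppose that $\mathcal D(\lambda)<\infty$, and put $c_n=C_n(R_n)$. The recursion reads

$$
c_n=1+J\lambda_n-R_n+E[c_{n+1}^+\mid\mathcal F_n].
$$

By induction every $c_n$ is integrable, so every $b_n$ is finite. Multiplying by $\varphi_n$ and summing gives, for any rule,

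$$
\mathcal L_N(\varphi,\lambda)+E[\varphi_Nc_{N+1}^+]
+\sum_{n=1}^NE\big[(\varphi_{n-1}-\varphi_n)c_n^++\varphi_nc_n^-\big]=\mathcal D(\lambda).
\tag{3.6}
$$

For $\varphi\in\Phi_J$, we insert (3.2) and let $N\to\infty$. This yields the *weak duality* inequality

$$
E[T]+\sum_{\nu\ge0}\lambda_\nu(Jp_\nu-D_\nu)
+\sum_{n\ge1}E\big[(\varphi_{n-1}-\varphi_n)c_n^++\varphi_nc_n^-\big]\le\mathcal D(\lambda).
\tag{3.7}
$$

All terms on the left are non-negative, so $\Gamma(J)\le\mathcal D(\lambda)$. Moreover, the equality $E[T]=\mathcal D(\lambda)$ forces

$$
\varphi_n=\begin{cases}\varphi_{n-1},&C_n(R_n)>0,\\ 0,&C_n(R_n)<0,\end{cases}
\qquad\text{a.s., for all }n\ge1,
\tag{3.8}
$$

as well as

$$
D_\nu=Jp_\nu\quad\text{whenever }\lambda_\nu>0 .
\tag{3.9}
$$

It remains to prove that both problems have solutions and that their values agree. We call a minimizer in (3.4) *least favorable*.

**Example 3.1.** For $\lambda=c\,(1+r,1,1,\dots)$ we have $R_n=c(1+S_n)$, where $S$ is the statistic in (1.1) with $S_0=r$. The thresholds $b_n$, $n\ge1$, are then all equal. The SR-$r$ rules therefore correspond to weights that are constant after time zero.

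## 4. Results

The first two assertions of the theorem need no further hypothesis. For uniqueness we use the following conditions.

**Assumption 4.1.**

(i) The law of $\Lambda_1$ under $P$ has no atoms.

(ii) This law charges every non-empty open subinterval of $(0,\infty)$.

**Theorem 4.2 (Solution of Pollak's problem).** *The function $\Gamma$ is an increasing homeomorphism of $(1,\infty)$. Given $\gamma>1$, let $J=\Gamma^{-1}(\gamma)$.*

*(a) Minimax rules exist, and the minimum in (2.1) is $J$. The dual problem (3.4) has value $\gamma$. It is solved by a sequence $\widetilde\lambda$ with*

$$
\widetilde\lambda_0>0,\qquad 0\le\widetilde\lambda_n\le\frac{\gamma-1}{J-1}\quad(n\ge0).
$$

*(b) A rule is minimax if and only if it belongs to $\Phi_J$ and satisfies (3.8) and (3.9) for $\widetilde\lambda$. More generally, a rule in $\Phi_J$ that satisfies these conditions for some bounded $\lambda\ge0$ is minimax.*

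*(c) Under Assumption 4.1(i), the minimax rule is almost surely unique and is not randomized. It is*

$$
\widetilde T=\inf\{n\ge1:R_n\ge b_n\},
\tag{4.1}
$$

*with $R_n$ and $b_n$ computed from $\widetilde\lambda$ by (3.1) and (3.5).*

*(d) Under both parts of Assumption 4.1, the least favorable sequence is unique.*

We prepare the proof with four lemmas. When $J$ is fixed, we write $\Gamma=\Gamma(J)$.

**Lemma 4.3.** *For $J\ge1$, the supremum in (2.2) is finite and attained. Every $\varphi\in\Phi_J$ satisfies*

$$
\sum_{k\ge n}p_k\le\Gamma p_n,\qquad \sum_{k\ge n}p_k\le\Gamma(1-1/\Gamma)^n .
\tag{4.2}
$$

*The function $\Gamma$ is continuous on $[1,\infty)$, with $\Gamma(1)=1$ and $\Gamma(J)\ge J$.*

*Proof.* If $p_n>0$, define a rule based on $X_{n+1},X_{n+2},\dots$ by

$$
\varphi'_k=E[\varphi_{n+k}\mid X_{n+1},\dots,X_{n+k}]/p_n .
$$

It has $p'_\nu=p_{n+\nu}/p_n$ and $D'_\nu=D_{n+\nu}/p_n$, so it belongs to $\Phi_J$.

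Take $m=\lceil2J\rceil$. After relabeling the observations, Markov's inequality gives $E[(1-\varphi'_m)L_m]\ge1/2$. Since $L_m$ is integrable, this implies $E[1-\varphi'_m]\ge\eta$, where $\eta>0$ depends only on $F$, $G$ and $J$. Thus $p_{n+m}\le(1-\eta)p_n$, and $\Gamma\le m/\eta$.

The bound $\sum_kp'_k\le\Gamma$ is the first inequality in (4.2). It shows that each tail sum is at most $1-1/\Gamma$ times the preceding one, which gives the second.

Any sequence of rules has a subsequence along which every $\varphi_n$ converges weakly in $L^2(\mathcal F_n)$. By boundedness, the convergence is also weak-\* in $L^\infty$, and the limit is a rule. Under this convergence $p_\nu$ is continuous and $D_\nu$ is lower semicontinuous. By (4.2), $E[T]$ is continuous on $\Phi_J$. Hence the supremum is attained.

The same argument, applied to maximizers at levels $J_k\downarrow J$, proves that $\Gamma$ is right-continuous. If $\varphi\in\Phi_J$ and $0<q<1$, then $(q^n\varphi_n)\in\Phi_{1+q(J-1)}$. Letting $q\uparrow1$ proves left-continuity.

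Finally, $D_0\le1$ forces $\varphi_1=0$, so $\Gamma(1)=1$. The rule $\varphi_n=(1-1/J)^n$ shows that $\Gamma(J)\ge J$. ∎

By (4.2), the slack $Jp_\nu-D_\nu$ of every feasible rule tends to zero. So no rule satisfies the constraints with a uniform margin, which is what the interior-point argument of [17] requires. The next lemma takes the place of that argument.

**Lemma 4.4.** *For $J>1$, there is a sequence $\widetilde\lambda$ with $\mathcal D(\widetilde\lambda)=\Gamma$ and $0\le\widetilde\lambda_n\le(\Gamma-1)/(J-1)$. Every minimizer of $\mathcal D$ has $\lambda_0>0$. Every maximizer in (2.2) has $p_n>0$ for all $n$.*

*Proof.* Let $\Gamma_N\le\Gamma$ be the maximum of $E[T]$ over the rules in $\Phi_J$ with $\varphi_{N+1}=0$, and let $\varphi$ attain it. This problem has $N+1$ linear constraints. They all hold strictly for the rule $q^n1_{\{n\le N\}}$ with $0<q<1-1/J$. The Lagrange multiplier theorem therefore provides $\lambda=\lambda^N\in[0,\infty)^{N+1}$ such that

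$$
\mathcal L_N(\varphi,\lambda)=\max_\psi\mathcal L_N(\psi,\lambda)=\Gamma_N
\tag{4.3}
$$

and (3.9) holds for $\nu\le N$.

• *We have $p_n>0$ for all $n\le N$.* Otherwise $p_n>0=p_{n+1}$ for some $n<N$. Then $D_n=p_n<Jp_n$, so $\lambda_n=0$. It follows that $E[\varphi_n(1-R_n)]\ge0$. For $n\ge1$, this is because truncation at $n-1$ cannot increase the Lagrangian. For $n=0$, it is because $R_0=0$.

Consequently $P(\varphi_n>0,\ R_n\le1)>0$. Now extend the rule by setting $\varphi_{n+1}=\varphi_n1_{\{\Lambda_{n+1}R_n<1\}}$. The Lagrangian increases by

$$
E\big[\varphi_{n+1}\big(1+(J-1)\lambda_{n+1}-\Lambda_{n+1}R_n\big)\big]
\ge E\big[\varphi_n(1-\Lambda_{n+1}R_n)^+\big].
$$

This is positive because $P(\Lambda_1<1)>0$, contradicting (4.3).

• *The multipliers are bounded uniformly in $N$.* Truncate $\varphi$ at $n\le N$. The resulting rule is feasible, and its slack in constraint $n$ is $(J-1)p_n$. Hence (3.2) and (4.3) give

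$$
\sum_{k\le n}p_k+\lambda_n(J-1)p_n\le\Gamma_N=\sum_{k\le N}p_k .
$$

By (4.2), $\lambda_n(J-1)p_n\le(\Gamma-1)p_n$. Since $p_n>0$, we obtain $\lambda_n\le(\Gamma-1)/(J-1)$.

• *Passage to the limit.* Along a subsequence, $\lambda^N$ converges coordinatewise to some $\widetilde\lambda$. For any rule $\psi$ and any $M\le N$, applying (4.3) to the truncation of $\psi$ at $M$ gives $\mathcal L_M(\psi,\lambda^N)\le\Gamma$. Let $N\to\infty$, then take the supremum over $\psi$ and $M$. We get $\mathcal D(\widetilde\lambda)\le\Gamma$, and weak duality gives equality.

If $\lambda_0=0$, then (3.3) and weak duality give

$$
\mathcal D(\lambda)=1+\mathcal D(\lambda_1,\lambda_2,\dots)^+\ge1+\Gamma,
$$

so $\lambda$ is not a minimizer.

Finally, suppose that a maximizer in (2.2) has $p_n>0=p_{n+1}$. It satisfies (3.9) for $\widetilde\lambda$ and maximizes $\mathcal L_{n+1}(\cdot,\widetilde\lambda)$. The argument of the first step shows that this is impossible. ∎

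**Lemma 4.5.** *If $\varphi\in\Phi_J$ satisfies (3.8) and (3.9) for a bounded $\lambda\ge0$, then $E[T]=\mathcal D(\lambda)=\Gamma$.*

*Proof.* Put $B=1+J\sup_n\lambda_n$. For $M>N$, the variable $C^M_{N+1}(R_{N+1})^+$ is the conditional expected reward from continuing, starting at time $N+1$, for as long as $C_n^M(R_n)>0$. Each step earns $1+J\lambda_n-R_n\le B$. Since $C_n^M\le C_n$, condition (3.8) gives $\varphi_n=\varphi_N$ throughout this stretch. Letting $M\to\infty$, we find

$$
E\big[\varphi_NC_{N+1}(R_{N+1})^+\big]\le B\sum_{n>N}p_n .
$$

The case $N=0$ shows that $\mathcal D(\lambda)<\infty$, so (3.6) applies. There the second term tends to zero and the sum vanishes. Also $\sum_\nu\lambda_\nu p_\nu<\infty$, so (3.2) and (3.9) give $\mathcal L_N(\varphi,\lambda)\to E[T]$. Thus $E[T]=\mathcal D(\lambda)$, and weak duality completes the proof. ∎

The last lemma recovers the weights from the rule.

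**Lemma 4.6.** *Let Assumption 4.1 hold. Consider pairs of sequences $(\lambda,b)$ and $(\lambda',b')$ with non-negative weights, with $\lambda_0,\lambda'_0>0$, and with $\lambda_n<b_n<\infty$ and $\lambda'_n<b'_n<\infty$ for $n\ge1$. Suppose that they define, through (3.1) and (4.1), the same rule $T$, and that $P(T>n)>0$ for all $n$. Then $(\lambda',b')=c(\lambda,b)$ for some $c>0$.*

*Proof.* The vectors $(\Lambda_1,\dots,\Lambda_n)$ for which neither rule has stopped by time $n$ form a non-empty open subset of $(0,\infty)^n$. On this set, the two rules stop at $n+1$ when $\Lambda_{n+1}$ reaches, respectively,

$$
(b_{n+1}-\lambda_{n+1})/R_n\qquad\text{and}\qquad(b'_{n+1}-\lambda'_{n+1})/R'_n .
$$

By Assumption 4.1(ii) and continuity, these cutoffs agree throughout the set. So the polynomials $R_n$ and $R'_n$ in $\Lambda_1,\dots,\Lambda_n$ are proportional. Their coefficients are the weights, whence $\lambda'=c\lambda$ with $c=\lambda'_0/\lambda_0$. Equality of the cutoffs now gives $b'=cb$. ∎

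*Proof of Theorem 4.2.* By Lemmas 4.3 and 4.4 and inequality (3.7), maximizers in (2.2) exist. Each of them satisfies (3.8) and (3.9) for every minimizer of $\mathcal D$. Since $\widetilde\lambda_0>0$, each has $D_0=J$. Thus $\Gamma$ is strictly increasing, and it is a homeomorphism by Lemma 4.3. It follows that (2.1) and (2.2) have the same solutions when $\gamma=\Gamma(J)$. Together with Lemma 4.5, this proves (a) and (b).

Under Assumption 4.1(i), the variable $R_n=\Lambda_nR_{n-1}+\widetilde\lambda_n$ has no atoms for $n\ge1$, because $R_{n-1}>0$. Condition (3.8) becomes $\varphi_n=\varphi_{n-1}1_{\{R_n<b_n\}}$ almost surely. This proves (c).

For (d), let $\lambda$ and $\lambda'$ both minimize $\mathcal D$. They give the same rule (4.1). By Lemma 4.6, $(\lambda',b')=c(\lambda,b)$, and we may assume $c\le1$. The functions $C'_n(cx)/c$ are obtained from (3.3) with weights $\lambda$, and with the constant $1$ replaced by $1/c$. Hence

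$$
C'_1(cx)/c\ge C_1(x)+1/c-1 .
$$

Since $C_1(R_1)$ is almost surely finite, Assumption 4.1(ii) shows that $C_1$ is finite on $(\lambda_1,\infty)$. Being convex, it is continuous there, so $C_1(b_1)=0$. Likewise $C'_1(cb_1)=0$. Taking $x=b_1$ gives $c=1$. ∎

Call a rule an *equalizer* if its conditional delay is the same for all $\nu$.

**Corollary 4.7.**

*(a) Suppose that Assumption 4.1(i) holds and that the support of $\Lambda_1$ is an interval. Then the SRP rule is not minimax for any $\gamma>1$.*

*(b) Let both parts of Assumption 4.1 hold. Suppose that $S_0=r\ge0$ and that $\inf\{n\ge1:S_n\ge A_n\}$ is minimax, for some thresholds $A_n\in(0,\infty)$. Then $A_n$ is constant and the rule is an equalizer.*

*Proof.* (a) Let $Q_A$ be the quasi-stationary distribution. It is the law of $(1+S_0)\Lambda_1$ given $T>1$, so it has no atoms. The SRP rule has $\varphi_1=h(\Lambda_1)$, where

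$$
h(\ell)=Q_A\{x:(1+x)\ell<A\}
$$

is continuous. If the rule were minimax, Theorem 4.2(c) would force $h$ to take only the values $0$ and $1$ on the support of $\Lambda_1$. Then $h$ would be constant there. But the run length is geometric under $P$, so $E[\varphi_1]=1-1/\gamma\in(0,1)$.

(b) By Example 3.1 and Lemma 4.6, we have $\widetilde\lambda=c(1+r,1,1,\dots)$ and $b_n=c(1+A_n)$. These thresholds are equal, and (3.9) holds at every $\nu$. ∎

Polunchenko and Tartakovsky [15] proved that an SR-$r$ equalizer is minimax. Under Assumption 4.1, their sufficient condition is therefore also necessary.

## 5. Extensions and ramifications

**Remark 5.1 (Computation).** The number $\Gamma_N$ in (4.3) is the minimum over $[0,\infty)^{N+1}$ of the convex function $\lambda\mapsto C_0^N(\lambda_0)$. This function is evaluated by the one-dimensional recursion (3.3). Truncating an optimal rule and using (4.2) gives

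$$
0\le\Gamma-\Gamma_N\le\Gamma(1-1/\Gamma)^{N+1}.
$$

By the proof of Lemma 4.4, every limit point of the finite-horizon minimizers is least favorable. Under Assumption 4.1, they converge coordinatewise to $\widetilde\lambda$.

### 5.1. A shift in a Gaussian mean

Non-constant weights are needed even in the most familiar model.

**Proposition 5.2.** *Let $F=\mathcal N(0,1)$ and $G=\mathcal N(\theta,1)$, with $\theta>0$. The SRP rule is never minimax. For every $\gamma$ outside a countable set, no SR-$r$ rule is minimax, even with time-dependent thresholds.*

*Proof.* By Corollary 4.7, it suffices to show that only countably many pairs $(r,A)$ give an equalizer.

Let $d(x)$ be the mean of (1.1) under $P_0$ when $S_0=x$. Let $g$ be the $\mathcal N(0,\theta^2)$ density, and put $a=\log A$ and $z=\log(1+x)$. Define

$$
Kf(x)=\int_{-\infty}^af(e^v)\,g(v-z+\theta^2/2)\,dv,
$$

and define $K_0$ in the same way with $-\theta^2/2$ in place of $\theta^2/2$. Then $d=1+K_0d$. The function $d$ is non-increasing by pathwise comparison, and this equation shows that $d'<0$.

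The rule is an equalizer precisely when $K^nf(r)=0$ for all $n$, where $f=d-d(r)$. The case $n=1$ requires $0<r<A$.

• *For small $A$, the numbers $Kf(r)$ and $K^2f(r)$ cannot both vanish.* Suppose that $Kf(r)=0$, and put $z_r=\log(1+r)$ and $w=z-z_r$. Factoring the Gaussian kernel and subtracting a multiple of $Kf(r)$, we obtain

$$
Kf(x)=e^{w/2-(z^2-z_r^2)/(2\theta^2)}\,\frac w{\theta^2}
\int_{-\infty}^af(e^v)\Big(\int_{\log r}^ve^{wu/\theta^2}du\Big)g(v-z_r+\theta^2/2)\,dv .
$$

The sign of $f(e^v)$ is that of $\log r-v$. So $-Kf/w$ is the exponential prefactor times a positive mixture of the functions $e^{wu/\theta^2}$ with $u\le a$. Therefore

$$
\partial_z\log(-Kf/w)\le\tfrac12+a/\theta^2 .
\tag{5.1}
$$

As $A\to0$, we have $d\to1$ uniformly. For $a<-\theta$, the first two $z$-derivatives of the kernel of $K_0$ have constant signs on $v<a$. Hence the first two $z$-derivatives of $d$ are asymptotic to those of $K_01$. Uniformly for $0\le z\le A$, this gives

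$$
\partial_zd=-(1+o(1))\,g(a-\theta^2/2),\qquad
\partial_z^2d=(1+o(1))\frac a{\theta^2}\,\partial_zd .
$$

Since $f/w=\int_0^1(\partial_zd)(z_r+sw)\,ds$, it follows that

$$
\partial_z\log(-f/w)=(1+o(1))\frac a{2\theta^2}.
\tag{5.2}
$$

As $a\to-\infty$, (5.1) and (5.2) show that $Kf/f$ is strictly decreasing on $[0,A]$. Let $c$ be its limiting value at $r$. Then $Kf-cf>0$ on $[0,A]\setminus\{r\}$, and so

$$
K^2f(r)=K(Kf-cf)(r)>0 .
$$

• *Continuation in $A$.* Rescale $[0,A]$ to $[0,1]$. The operators $K$ and $K_0$ on $C[0,1]$ are then compact, strongly positive and real-analytic in $A$, and $\|K_0\|<1$. By the Krein–Rutman theorem, $K$ has a simple dominant eigenvalue. Analytic perturbation theory shows that its normalized left eigenmeasure $Q_A$ is analytic in $A$. The same is true of $d=(I-K_0)^{-1}1$.

The conditional law of $S_n$ given $T>n$ tends to $Q_A$. An equalizer must therefore satisfy $d(r)=\int d\,dQ_A$. This equation has a unique root $r(A)\in(0,A)$, which is analytic because $d'<0$.

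With $r=r(A)$, the function $A\mapsto(Kf(r))^2+(K^2f(r))^2$ is analytic on $(0,\infty)$ and positive for small $A$. It has at most countably many zeros. ∎

### 5.2. Brownian motion

Let $X$ be a standard Brownian motion under $P$, and let it acquire drift $\mu\ne0$ at time $\nu\ge0$ under $P_\nu$. By scaling we take $\mu^2=2$, and we put $L_t=e^{\mu X_t-t}$. Rules are randomized stopping times of the augmented filtration. The quantities $\mathcal J$, $\Gamma$, $p_\nu$ and $D_\nu$ keep their meanings.

The Shiryaev–Roberts statistic is now

$$
S_t=S_0L_t+\int_0^t\frac{L_t}{L_s}\,ds .
$$

It is stopped on reaching $A$. The SR-$r$ rule has $S_0=r\in[0,A)$, and the SRP rule draws $S_0$ from the quasi-stationary density on $(0,A)$.

**Theorem 5.3.** *For every $\gamma>0$, problem (2.1) has an almost surely unique solution. There are a locally finite measure $\lambda$ on $[0,\infty)$, charging every neighborhood of zero, and a function $b:(0,\infty)\to[0,\infty]$ such that the solution is*

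$$
\widetilde T=\inf\{t>0:R_t\ge b(t)\},\qquad R_t=\int_{[0,t]}\frac{L_t}{L_s}\,\lambda(ds).
$$

*With $J=\mathcal J(\widetilde T)$, we have $D_\nu=Jp_\nu$ for $\lambda$-almost every $\nu$. Neither the SRP rule nor any SR-$r$ rule is minimax, for any $\gamma$.*

*Proof.* Fix $J>0$. We first solve (2.2).

• *Existence.* The argument of Lemma 4.3, with $m=2J$, gives uniform exponential tails for feasible rules. It also gives $\Gamma(0+)=0$.

By the Baxter–Chacon compactness theorem [1], a maximizing sequence has a subsequence $T_j$ and a limiting rule $T$ such that $E[\xi k(T_j)]\to E[\xi k(T)]$. Here $\xi$ is any integrable functional of $X$, and $k$ is any continuous function on $[0,\infty]$. Thus $E[T]=\Gamma$. Fatou's lemma, applied to

$$
D_\nu=\int_\nu^\infty E\big[1_{\{T>t\}}L_t/L_\nu\big]\,dt,
$$

gives $D_\nu\le Jp_\nu$ at the continuity points of $p$. Limits from the right extend this to all $\nu$.

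From now on, $T$ is any maximizer. It is almost surely positive. Otherwise, conditioning on $\{T>0\}$, which is independent of $X$ by Blumenthal's law, would preserve feasibility and increase the mean.

• *A least favorable measure.* Sample $X$ with step $h<J/2$, and apply Theorem 4.2 with delay level $(J-h)/h$. Let $T_h$ be the resulting rule in real time, and put $\lambda^h=\sum_n\widetilde\lambda_n\delta_{nh}$.

By (4.1), $T_h$ is non-increasing in each sampled likelihood ratio. For $nh\le\nu<(n+1)h$, stochastic comparison of the $(n+1)$st ratio gives

$$
E_\nu[T_h-\nu\mid T_h>\nu]\le E_{(n+1)h}[T_h-nh\mid T_h>nh]\le h+(J-h).
$$

So $T_h$ is feasible in continuous time, and $E[T_h]\le\Gamma$. Discrete strong duality now yields

$$
E[\tau]+(J-h)E\big[\lambda^h[0,\tau)\big]-\int E_s[(\tau-s)^+]\,\lambda^h(ds)\le\Gamma
\tag{5.3}
$$

for every bounded rule $\tau$ with values in $\{h,2h,\dots\}$. Such a rule may use the path between sampling times, since the Brownian bridges act as independent randomization.

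Take $\tau=(n+1)h$ and write $m_n=\lambda^h[0,nh]$. Then (5.3) gives

$$
(J-2h)m_n\le\Gamma+h\sum_{k<n}m_k .
$$

By Gronwall's inequality, the measures $\lambda^h$ are locally bounded as $h\to0$. Let $\lambda$ be a vague limit point on $[0,\infty)$, and set

$$
Y_t=t+J\lambda[0,t]-\int_0^tR_s\,ds .
$$

For a bounded rule $\tau$ and $h<\varepsilon$, apply (5.3) to $\tau+\varepsilon$ rounded up to the grid. Along the chosen subsequence, $\liminf\lambda^h[0,\tau+\varepsilon)\ge\lambda[0,\tau]$. Also, $s\mapsto E_s[(\tau+2\varepsilon-s)^+]$ is continuous with compact support. Letting $h\to0$ and then $\varepsilon\to0$, we obtain $E[Y_\tau]\le\Gamma$.

On the other hand,

$$
E[Y_{T\wedge t}]\ge E[T\wedge t]+\int_{[0,t]}(Jp_s-D_s)\,\lambda(ds).
$$

We conclude that

$$
E[Y_{T\wedge t}]\to\Gamma\quad(t\to\infty),\qquad D_s=Jp_s\quad\lambda\text{-a.e.}
\tag{5.4}
$$

Suppose that $\lambda[0,\varepsilon)=0$ for some $\varepsilon>0$. Wait until time $\varepsilon$, then apply $T\wedge t$ to the subsequent increments. The expected value of $Y$ at this rule is at least $\varepsilon+E[T\wedge t]$, which exceeds $\Gamma$ for large $t$. Hence $\lambda[0,\varepsilon)>0$ for all $\varepsilon>0$.

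In particular, $R_\varepsilon$ has no atoms. Indeed, given the bridge of $X$ on $[0,\varepsilon]$, it is strictly monotone in $X_\varepsilon$.

It also follows from (5.4) that $\mathcal J(T)=J$, so $\Gamma$ is strictly increasing. Right-continuity follows from compactness. For left-continuity, stop $T$ at an independent exponential time of small rate $\delta$. By Jensen's inequality, this reduces the worst delay to at most $(1-e^{-\delta J})/\delta<J$. Since $\Gamma(J)\ge J$, the function $\Gamma$ is a homeomorphism of $(0,\infty)$, and (2.1) is again equivalent to (2.2).

• *Structure and uniqueness.* Define

$$
V(t,x)=\sup_{\tau\ge t\text{ bounded}}E[Y_\tau-Y_t\mid R_t=x],\qquad
b(t)=\inf\{x\ge0:V(t,x)=0\}.
$$

The function $V(t,\cdot)$ is non-negative, non-increasing, convex and lower semicontinuous. It vanishes exactly on $[b(t),\infty)$.

Let $V^H$ be the same supremum restricted to $\tau\le H$. The process $Y$ is right-continuous and has an integrable supremum in absolute value on $[0,H]$. By optimal stopping theory [3, 11], its Snell envelope is the right-continuous supermartingale $Y_t+V^H(t,R_t)$. Let $H\to\infty$ and put $Z_t=Y_t+V(t,R_t)$. For bounded stopping times $\sigma\le\tau$, we obtain

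$$
E[Y_\tau\mid\mathcal F_\sigma]\le Z_\sigma,\qquad E[Z_\sigma]\le\Gamma .
\tag{5.5}
$$

Here the filtration includes the randomization. Together with (5.4), this gives

$$
V(T,R_T)=0\quad\text{a.s.},\qquad E[V(t,R_t);\,T>t]\to0 .
$$

Fix $\varepsilon>0$. Let $T_\varepsilon=\inf\{t\ge\varepsilon:R_t\ge b(t)\}$ and $\sigma=T\wedge T_\varepsilon$. On $\{T>\varepsilon\}$ we have $\sigma=T_\varepsilon$. Right-continuity of each $V^H(t,R_t)$ gives $V(\sigma,R_\sigma)=0$. By (5.5),

$$
E[Y_{T\wedge t}]\le E[Y_{\sigma\wedge t}]+E[V(t,R_t);\,T>t],
$$

so $E[Y_{\sigma\wedge t}]\to\Gamma$ as well.

Let $\tau$ be either $\sigma$ or $T$. For $t>\varepsilon$, the variable $Z_{T\wedge\varepsilon}-E[Y_{\tau\wedge t}\mid\mathcal F_{T\wedge\varepsilon}]$ is non-negative, and its mean tends to zero. Thus, on $\{T>\varepsilon\}$,

$$
E[Y_{\tau\wedge t}-Y_\varepsilon\mid\mathcal F_\varepsilon]\to V(\varepsilon,R_\varepsilon)\quad\text{in }L^1 .
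$$

Using the same continuation from the state $x$ changes the left side by $-(x-R_\varepsilon)E_\varepsilon[\tau\wedge t-\varepsilon\mid\mathcal F_\varepsilon]$. Passing to the limit along a subsequence, we get

$$
V(\varepsilon,x)\ge V(\varepsilon,R_\varepsilon)-(x-R_\varepsilon)\,E_\varepsilon[\tau-\varepsilon\mid\mathcal F_\varepsilon]
$$

for all rational $x\ge0$, almost surely on $\{T>\varepsilon\}$. As $R_\varepsilon$ has no atoms, the convex function $V(\varepsilon,\cdot)$ is almost surely differentiable at $R_\varepsilon$. Hence

$$
E_\varepsilon[\tau-\varepsilon\mid\mathcal F_\varepsilon]=-V_x(\varepsilon,R_\varepsilon)<\infty
\quad\text{on }\{T>\varepsilon\}.
\tag{5.6}
$$

This holds for both $\sigma$ and $T$, and $\sigma\le T$. So $T=T_\varepsilon$ on $\{T>\varepsilon\}$, almost surely under $P_\varepsilon$. By local equivalence of the measures, the same is true under $P$. Letting $\varepsilon\downarrow0$ proves that $T=\widetilde T$.

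• *The SRP rule.* Write $S^0$ for the statistic started at zero. Given $X$, the SRP rule survives time $t$ with probability $Q_A[0,M_t)$, where

$$
M_t=\min_{s\le t}(A-S_s^0)/L_s .
$$

This probability moves continuously from $1$ to $0$. The rule is therefore randomized, and it differs from $\widetilde T$.

• *A minimax SR-$r$ rule would be an equalizer.* Let $d(x)$ be the mean time for $S$ to reach $A$ from $x$ after the change. The post-change generator is $(1+2x)\partial_x+x^2\partial_x^2$. Solving the corresponding equation gives $d(x)=\int_x^Aw(y)\,dy$, where

$$
w(x)=\int_0^\infty\frac{e^{-u}}{(1+ux)^2}\,du,\qquad x^2w'+(1+2x)w=1 .
\tag{5.7}
$$

Thus $d$ is smooth and strictly decreasing on $[0,A]$.

Suppose that $T$ is an SR-$r$ rule. By (5.6), $d(S_t)=-V_x(t,R_t)$ almost surely on $\{T>t\}$. Convexity of $V(t,\cdot)$ then gives

$$
(S_t-S'_t)(R_t-R'_t)\ge0
$$

for almost every pair of paths in this event. The event is a non-empty open set of continuous paths, and Wiener measure has full support. So the inequality holds for every such pair.

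Parametrize paths by $\ell(s)=L_t/L_s$. Then $S_t$ and $R_t$ are the integrals of $\ell$ against $r\delta_0+ds$ and $\lambda$, respectively. Perturb $\ell$ by small multiples of continuous functions that vanish at $t$. On these functions the two integrals have a non-negative product, so they are proportional as linear functionals. As $t$ is arbitrary, $\lambda=c(r\delta_0+ds)$ for some $c>0$. By (5.4) and continuity,

$$
E[d(S_t)-J;\ T>t]=0\qquad\text{for all }t\ge0 .
\tag{5.8}
$$

• *No SR-$r$ rule is an equalizer.* The pre-change generator is $\mathcal A=\partial_x+x^2\partial_x^2$. Since $P(T\le t)=o(t^3)$ as $t\to0$, repeated use of Dynkin's formula in (5.8) gives $\mathcal A^kd(r)=0$ for $k=1,2,3$.

Put $v=xw$. From (5.7),

$$
x^2v'=x-(1+x)v,\qquad \mathcal Ad=2v-1,\qquad \mathcal Av=(2+3/x)v-2 .
$$

The condition for $k=1$ gives $r>0$ and $v(r)=1/2$. The condition for $k=2$ then gives $r=3/2$, and hence $v'(r)=1/9$. But in that case

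$$
\mathcal A^2v(r)=\Big(\frac6r-\frac3{r^2}\Big)v(r)-6v'(r)=\frac43-\frac23\ne0,
$$

which contradicts the condition for $k=3$. ∎

## 6. Comparisons and conclusion

The best earlier lower bounds for (2.1) that we know use particular choices of weights. Constant weights underlie the integral optimality of the Shiryaev–Roberts rule, proved by Pollak and Tartakovsky [13] and, for Brownian motion, by Feinberg and Shiryaev [5]. An additional weight at zero gives the bound used in [10] and [15], which are the works closest to ours. Theorem 4.2 shows that optimizing over all weights closes the duality gap in every model and at every level. Proposition 5.2 and Theorem 5.3 show that the smaller family does not suffice.

The other general results are asymptotic. Pollak [12] and Tartakovsky, Pollak and Polunchenko [20] established optimality up to $o(1)$ for the SRP rule and for suitably tuned SR-$r$ rules. For Brownian motion, see Burnaev, Feinberg and Shiryaev [2] and Polunchenko [14]. The latter proves near-minimaxity of the SRP rule and leaves its exact minimaxity open. Theorem 5.3 answers that question in the negative for every $\gamma$.

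Lagrange multipliers have a long history in constrained optimal stopping and sequential testing; see Kennedy [6] and Fauß and Zoubir [4]. Ritov [16] treated Lorden's criterion through a least favorable change point that may depend on the past observations. In Pollak's problem the weights must be deterministic.

From Rudloff and Karatzas [17] we have taken the overall scheme of compactness, dual attainment and complementary slackness. Three further steps were needed here: the multiplier bound in Lemma 4.4, the limiting argument in Lemma 4.5, and the recovery of the weights from the rule. The last of these is what allows the necessary conditions to exclude particular procedures.

Like least favorable distributions in testing, the optimal weights are determined by a convex program, and we do not give a closed formula for them. We have shown that the minimax rule equalizes the delay at the change points that carry weight. Whether every change point carries weight is not decided here.

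## References

[1] Baxter, J.R. and Chacon, R.V. (1977). Compactness of stopping times. *Z. Wahrsch. Verw. Gebiete* **40** 169–181.

[2] Burnaev, E.V., Feinberg, E.A. and Shiryaev, A.N. (2009). On asymptotic optimality of the second order in the minimax quickest detection problem of drift change for Brownian motion. *Theory Probab. Appl.* **53** 519–536.

[3] El Karoui, N. (1981). Les aspects probabilistes du contrôle stochastique. *Lecture Notes in Math.* **876** 73–238. Springer.

[4] Fauß, M. and Zoubir, A.M. (2015). A linear programming approach to sequential hypothesis testing. *Sequential Anal.* **34** 235–263.

[5] Feinberg, E.A. and Shiryaev, A.N. (2006). Quickest detection of drift change for Brownian motion in generalized Bayesian and minimax settings. *Statist. Decisions* **24** 445–470.

[6] Kennedy, D.P. (1982). On a constrained optimal stopping problem. *J. Appl. Probab.* **19** 631–641.

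[7] Lorden, G. (1971). Procedures for reacting to a change in distribution. *Ann. Math. Statist.* **42** 1897–1908.

[8] Mei, Y. (2006). Comments on "A note on optimal detection of a change in distribution", by Benjamin Yakir. *Ann. Statist.* **34** 1570–1576.

[9] Moustakides, G.V. (1986). Optimal stopping times for detecting changes in distributions. *Ann. Statist.* **14** 1379–1387.

[10] Moustakides, G.V., Polunchenko, A.S. and Tartakovsky, A.G. (2011). A numerical approach to performance analysis of quickest change-point detection procedures. *Statist. Sinica* **21** 571–596.

[11] Peskir, G. and Shiryaev, A.N. (2006). *Optimal Stopping and Free-Boundary Problems*. Birkhäuser.

[12] Pollak, M. (1985). Optimal detection of a change in distribution. *Ann. Statist.* **13** 206–227.

[13] Pollak, M. and Tartakovsky, A.G. (2009). Optimality properties of the Shiryaev–Roberts procedure. *Statist. Sinica* **19** 1729–1739.

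[14] Polunchenko, A.S. (2018). Asymptotic near-minimaxity of the randomized Shiryaev–Roberts–Pollak change-point detection procedure in continuous time. *Theory Probab. Appl.* **62**.

[15] Polunchenko, A.S. and Tartakovsky, A.G. (2010). On optimality of the Shiryaev–Roberts procedure for detecting a change in distribution. *Ann. Statist.* **38** 3445–3457.

[16] Ritov, Y. (1990). Decision theoretic optimality of the CUSUM procedure. *Ann. Statist.* **18** 1464–1469.

[17] Rudloff, B. and Karatzas, I. (2010). Testing composite hypotheses via convex duality. *Bernoulli* **16** 1224–1239.

[18] Shiryaev, A.N. (1963). On optimum methods in quickest detection problems. *Theory Probab. Appl.* **8** 22–46.

[19] Tartakovsky, A., Nikiforov, I. and Basseville, M. (2014). *Sequential Analysis: Hypothesis Testing and Changepoint Detection*. CRC Press.

[20] Tartakovsky, A.G., Pollak, M. and Polunchenko, A.S. (2012). Third-order asymptotic optimality of the generalized Shiryaev–Roberts changepoint detection procedures. *Theory Probab. Appl.* **56** 457–484.

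[21] Yakir, B. (1997). A note on optimal detection of a change in distribution. *Ann. Statist.* **25** 2117–2126.
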